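\documentclass[prd,nofootinbib]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Late-time tail and critical quasinormal mode of the gravitating Skyrmion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relaxation of spherically symmetric solutions of the Einstein-Skyrme model to a static soliton. We prove that small perturbations of any strictly linearly stable soliton exist globally and end in a $t^{-4}$ tail, and we determine its profile and its exact amplitude. The stability hypothesis is verified for every baryon number at weak coupling. For localized perturbations the amplitude is, to leading order, proportional to the dipole moment of the Skyrmion times the radiated mass. It is therefore quadratic in the perturbation and vanishes only for the Skyrmion itself. We also prove that if the stable branch ends in a solution with a zero mode, as it does numerically, then the damping and frequency of the slow quasinormal mode obey $\gamma\sim\omega^2$. This corrects the law $\gamma\sim\omega^3$ suggested by simulations.
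\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the approach to equilibrium in the spherically symmetric Einstein-Skyrme (ES) model and continues the numerical study of Zaj\k{a}c \cite{Z1}. According to numerical work \cite{BCh,HDS}, the model has a linearly stable soliton of baryon number $B=1$ for couplings $\alpha<\alpha_{crit}\simeq0.0404$, and at $\alpha_{crit}$ this Skyrmion merges with an unstable solution. It was observed in \cite{Z1} that relaxation to the Skyrmion consists of quasinormal ringing followed by a tail. For $\alpha>0$ the tail decays as $t^{-4}$, whereas linear theory predicts $t^{-5}$ for compactly supported perturbations. The data also suggested that the damping $\gamma$ and frequency $\omega$ of the ringing satisfy $\gamma\sim\omega^3$ as $\alpha\to\alpha_{crit}$. Neither law was derived.

The model of Skyrme \cite{Skyrme} is much better understood without gravity. There the $t^{-5}$ tail was explained in \cite{BChR}, linear stability was proved in \cite{CDSS}, global regularity in \cite{Li}, and scattering to the Skyrmion in \cite{Jeong}. With gravity, the tail has been computed in third-order perturbation theory around the vacuum \cite{BChRZ,Z2}, which avoids the soliton. That a varying Bondi mass slows the decay of higher multipoles is known from \cite{BR,LO,GK}. In particular, Luk and Oh \cite{LO} express tails through limits of higher radiation fields for a wide class of wave equations, assuming that the solution exists and decays weakly. Our amplitude is a limit of this type. To our knowledge, neither the decay rate nor the amplitude has been derived for the gravitating Skyrmion.

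Our main result, Theorem~\ref{th:tail}, concerns the full nonlinear system. If $S$ is a strictly stable soliton, small perturbations exist globally, and the chiral angle satisfies
\begin{equation}\label{main}
F(u,r)-S(r)=\big(\Lambda+o(1)\big)\,\frac{\eta(r)}{\sqrt{r^2+2\sin^2S}}\;\frac1{u^2(u+2r)^2}
\end{equation}
as the retarded time $u\to\infty$, uniformly in $r$. Here $\eta\sim r^2$ is the regular static solution of the pulsation equation, and $\Lambda$ is given by an exact formula. For localized perturbations of size $\varepsilon$ this formula yields
\[
\Lambda=-\tfrac{32}{3}\big(b+O(\varepsilon)\big)\,\Delta M ,
\]
where $b$ is the dipole moment of the Skyrmion and $\Delta M$ is the radiated mass. The tail is thus of second order, while around the vacuum it is of third order. Our second result, Theorem~\ref{th:qnm}, shows that the critical dispersion relation is $\gamma\sim\omega^2$ and gives the constant.

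All results are for spherical symmetry, and data are posed on an outgoing light cone. We prove strict stability for every $B\ge1$ and small $\alpha$. That it persists for $B=1$ up to $\alpha_{crit}$, and that the two branches merge there, is known only numerically. Where these facts are needed they appear as hypotheses.

The paper has the following plan. In Section II we rewrite the field equations as a transport equation. Section III treats linear stability and Section IV the quasinormal mode. In Section V we prove nonlinear stability and compute the tail.

\section{Settings}

We use the hedgehog ansatz and the units of \cite{Z1}, with the metric in Bondi form,
\[
ds^2=-e^{2\beta}N\,du^2-2e^{\beta}du\,dr+r^2g_{S^2},\qquad N=1-\frac{2m}{r},\qquad h=e^\beta N .
\]
Dots and primes denote $\partial_u$ and $\partial_r$. With $w=r^2+2\sin^2F$ and $V=2\sin^2F+r^{-2}\sin^4F$, the ES equations are
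\begin{gather}
\beta'=\frac{\alpha}{r}wF'^2,\qquad m'=\frac\alpha2\big(V+NwF'^2\big),\label{con}\\
\partial_u(wF')+(w\dot F)'=(hwF')'-\tfrac12w_F\big(hF'^2-2\dot FF'\big)-\tfrac12e^\beta V_F .\label{Feq}
\end{gather}
The remaining Einstein equation, for $\dot m$, follows from these (see below). We require $m(u,0)=0$ and $\beta(u,\infty)=0$. Then $M(u)=m(u,\infty)$ is the Bondi mass, and the free datum is $F(0,r)$. From (\ref{con}),
\begin{equation}\label{hprime}
h'=\frac{e^\beta}{r}\Big(\frac{2m}r-\alpha V\Big).
\end{equation}

We call a static solution $F=S(r)$ \emph{regular} if $N>0$, if $S/r$ and $m/r^3$ are analytic in $r^2$ near the center, and if $r^2(B\pi-S)$ and $m$ are analytic in $1/r$ near infinity. Its quantities carry the subscript $S$. Equation (\ref{Feq}) gives
\begin{equation}\label{Sexp}
S=B\pi-\frac b{r^2}-\frac{2M_Sb}{r^3}+O(r^{-4}),
\end{equation}
and we call $b$ the dipole moment. The tortoise coordinate is $\rho=\int_0^r dr/h_S$, and $t=u+\rho$.

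Fix a regular $S$. Following Li's flat-space transformation \cite{Li}, put
\[
\psi=\Phi(r,F),\qquad \Phi(r,y)=\int_{S(r)}^y\sqrt{r^2+2\sin^2y'}\,dy' .
\]
Let $A_j=(\partial_r^j\Phi)(r,F)$, regarded as functions of $(r,\psi)$, and let $Z=\sqrt w\,F'=\psi'-A_1$. We have $2\sqrt w\,\dot\psi'=2w\dot F'+2r\dot F+w_F\dot FF'$, and the total $r$-derivative of $A_1$ is $A_2+rF'/\sqrt w$. Hence (\ref{Feq}), divided by $\sqrt w$, becomes
\begin{equation}\label{psieq}
2\dot\psi'=(h\psi')'-e^\beta H,\qquad H=\frac{2\psi}{r^2}+P+\frac{2m}{r}E,
\end{equation}
where
\[
P=A_2+\frac{V_F}{2\sqrt w}-\frac{2\psi}{r^2}-\frac{\alpha VA_1}{r},\qquad E=\frac{A_1}r-A_2 .
\]
The static equation says that $H=0$ when $\psi=0$ and $m=m_S$. With $a=\sin F/r$ and $D=1+2a^2$, differentiation gives
\begin{equation}\label{ders}
\partial_\psi A_1=\frac1{rD},\qquad \partial_\psi E=\frac1{r^2D^2},\qquad
\partial_\psi\Big(A_2+\frac{V_F}{2\sqrt w}\Big)=\frac2{r^2}-\frac{4a^2(1+3a^2+3a^4)}{D^2}.
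\end{equation}

Varying the second constraint in (\ref{con}) on a fixed cone, and using the first, gives
\[
(e^\beta\delta m)'=\tfrac\alpha2\big[(e^\beta V_F+hw_FF'^2)\delta F+2hwF'\delta F'\big],
\]
which is the same as
\begin{equation}\label{var}
\big(e^\beta\delta m-\alpha hZ\,\delta\psi\big)'=-\alpha\big[(h\psi')'-e^\beta H\big]\delta\psi .
\end{equation}
For $\delta=\partial_u$, equations (\ref{var}) and (\ref{psieq}) yield the remaining Einstein equation,
\begin{equation}\label{flux}
e^\beta\dot m=\alpha\big(hZ\dot\psi-\dot\psi^2\big).
\end{equation}

Our dynamical variable is a dipole analogue of the one used by Christodoulou \cite{Chr} for the scalar field:
\begin{equation}\label{Ydef}
Y=\psi''+\frac2r\psi',\qquad \psi=\frac1r\int_0^r(r-s)sY\,ds,\qquad \psi'=\frac1{r^2}\int_0^rs^2Y\,ds .
\end{equation}
Applying $r^{-2}\partial_r r^2$ to (\ref{psieq}) we obtain the equivalent transport equation
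\begin{equation}\label{Yeq}
2\dot Y-hY'-2h'Y=Q,\qquad Q=\Big(h''-\frac{2h'}r\Big)\psi'-\frac{2h'\psi}{r^2}-\frac{(r^2e^\beta H_1)'}{r^2},
\end{equation}
where $H_1=P+\frac{2m}r\big(E+2\psi/r^2\big)$. Its characteristics, the rays $dr/du=-h/2$, are incoming. No boundary condition is needed at the center.

Let $\jr=1+r$ and $\Theta=r\partial_r$. We write $\cO_k^{p,q}$ for the Banach space of $f\in C^k(0,\infty)$ with $|\Theta^jf|\lesssim r^p\jr^{q-p}$ for $j\le k$. Thus $p$ and $q$ are the orders at zero and at infinity, and they add under multiplication. Set $X=\cO_2^{2,0}$.

\begin{lemma}\label{lem:str}
On a small ball around $0$ in $X$, the maps sending $\psi$ to
\[
h-1\in\cO_2^{0,-1},\qquad h'\in\cO_2^{1,-2},\qquad Q\in\cO_1^{1,-4},\qquad M\in\mathbb R
\]
are smooth with bounded derivatives, and $Q[0]=0$. If $\psi'=O(r^{-2})$ and $\psi_0=\psi(\infty)$, then $r^4Q\to2M\psi_0$ as $r\to\infty$.
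\end{lemma}

\begin{proof}
Write $\psi=\zeta r^2/\jr^2$. Say that $f(r,\zeta)$ has type $(p,q)$ if every $\Theta^j\partial_\zeta^lf$ is $O(r^p\jr^{q-p})$ for $|\zeta|\le1$. By the chain rule, such an $f$ defines a smooth map from a ball in $X$ to $\cO_2^{p,q}$.

Put $F=S+r\jr^{-2}\xi$. Then $\partial_\zeta\xi=D^{-1/2}$, with $\xi=0$ at $\zeta=0$. The right side has bounded derivatives of all orders in $(\log r,\xi)$ for $|\xi|\le1$, so $\xi$ has type $(0,0)$. It follows that $a$ has type $(0,-2)$ and $V$ has type $(2,-2)$.

At $\psi=0$ we have $A_1=-Z_S$, $A_2=-Z_S'-rS'/\sqrt{w_S}$ and $P=-2m_SE/r$. Integrating (\ref{ders}) from these values, we find that
\[
A_1\ \text{has type}\ (1,-1),\qquad E-\psi/r^2\ \text{has type}\ (0,-3),\qquad P\ \text{has type}\ (2,-4).
\]
Hence $Z\in\cO_1^{1,-1}$. The constraints give
\begin{equation}\label{metric}
\beta=-\alpha\int_r^\infty\frac{Z^2}{s}ds\in\cO_2^{0,-2},\qquad
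m=\frac\alpha2e^{-\beta}\int_0^re^\beta(V+Z^2)\,ds\in\cO_2^{3,0},
\end{equation}
and so $H_1\in\cO_2^{2,-3}$. All these depend smoothly on $\psi$. The first assertion now follows from (\ref{hprime}) and (\ref{Yeq}).

If $\psi'=O(r^{-2})$, then $h'=2M/r^2+O(r^{-3})$ and $e^\beta H_1=6M\psi_0/r^3+O(r^{-4})$, and the last expansion may be differentiated. The three terms of $r^4Q$ tend to $0$, $-4M\psi_0$ and $6M\psi_0$.
\end{proof}

\section{Linear stability of the gravitating Skyrmion}

At $\psi=0$, identity (\ref{var}) gives $\delta m=\alpha N_SZ_S\,\delta\psi$, as in \cite{HDS}. The variation of $\beta$ drops out of (\ref{psieq}) because $H=0$. The pulsation equation is therefore local:
\begin{equation}\label{puls}
2\dot\psi'=(h_S\psi')'-U\psi,\qquad U=\frac{2h_S}{r^2}+U_1,\qquad
U_1=e^{\beta_S}\Big(\partial_\psi H_1+\frac{2\alpha N_SZ_S}{r}E\Big)\Big|_{\psi=0}.
\end{equation}
Here $U_1\in\cO_k^{0,-3}$ for all $k$. The linearization of $Q$ is
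\begin{equation}\label{K}
K\psi=\Big(h_S''-\frac{2h_S'}r\Big)\psi'-\frac{2h_S'\psi}{r^2}-\frac{(r^2U_1\psi)'}{r^2}.
\end{equation}
It is a first-order operator whose coefficients of $\psi$ and $\Theta\psi$ lie in $\cO_k^{-1,-4}$.

Static solutions of (\ref{puls}) behave like $r^2$ or $r^{-1}$ at each end. Let $\eta$ be the one that is $O(r^2)$ at the center. If $\eta$ decays at infinity we call it a \emph{zero mode}. We call $S$ \emph{strictly stable} if $\eta$ has no zeros in $(0,\infty)$ and is not a zero mode. This is the usual condition that the pulsation operator have no eigenvalue $\le0$. In that case we normalize $\eta/r^2\to1$ at infinity, so that $\eta\asymp r^2$ on $(0,\infty)$. For bounded $\psi$ that are $O(r^2)$ at the center, integration by parts gives
\begin{equation}\label{energy}
\cE[\psi]:=\int_0^\infty\big(h_S\psi'^2+U\psi^2\big)dr=\int_0^\infty h_S\eta^2\big((\psi/\eta)'\big)^2dr\ \asymp\int_0^\infty\Big(\psi'^2+\frac{\psi^2}{r^2}\Big)dr .
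\end{equation}
The last step is Hardy's inequality $\int r^2g^2\le\frac49\int r^4g'^2$ for $g=\psi/\eta$.

\begin{proposition}\label{prop:branch}
For every $B\ge1$ there is $\alpha_B>0$ such that the flat Skyrmion of degree $B$ continues to a branch of strictly stable regular solutions with $b>0$ for $0\le\alpha<\alpha_B$. More generally, any regular solution without a zero mode lies on a locally unique branch parametrized by $\alpha$, and strict stability is an open condition along it.
\end{proposition}

\begin{proof}
We first construct local solutions, in the standard way (cf.\ \cite{BFM}). Near the center, use $0$ in place of $S$ in the definition of $\psi$, and put $\psi=r^2\chi$, $m=r^3n$. By (\ref{ders}) the static equations take the form
\[
\Theta^2\chi+3\Theta\chi=r^2g_1,\qquad \Theta n+3n=g_2 .
\]
The $g_i$ are analytic in $(r^2,\chi,\Theta\chi,n,\alpha)$, and $g_2$ is independent of $n$ at $r=0$. Near infinity put $x=1/r$, $F=B\pi-x^2p$ and $\Theta_x=x\partial_x$. Then
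\[
\Theta_x^2p+3\Theta_xp=xg_3,\qquad \Theta_xm=xg_4,
\]
again with analytic right sides.

Adjoining $r^2$, respectively $x$, as an unknown makes each system autonomous. The equilibria have exactly one positive eigenvalue, and the other eigenvalues are $0$ or $-3$. Their unstable curves form analytic families of solutions, with parameters $(\alpha,S'(0))$ at the center and $(\alpha,b,M_S)$ at infinity. A solution that tends to an equilibrium does so at the rate $r^2$, respectively $x$, by the displayed equations. It therefore belongs to the family.

Regular solutions are obtained by matching $(F,F',m)$ at $r=1$, which gives three equations for $(S'(0),b,M_S)$. A null vector of the Jacobian yields a static solution of (\ref{puls}) that is regular at the center and decays at infinity. If there is no zero mode, this solution vanishes. Then $\delta m=0$ too, so the vector is zero and the implicit function theorem applies.

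For openness, take $R$ so large that $U>0$ on $[R,\infty)$ for all nearby solutions, and that $\eta'(R)>0$. The conditions $\eta>0$ on $(0,R]$ and $\eta'(R)>0$ persist. They force $h_S\eta'$ to increase for $r>R$, so $\eta$ is positive and unbounded.

It remains to treat $\alpha=0$. McLeod and Troy \cite{MT} (see the summary in Section 2 of \cite{Jeong}) constructed for each $B\ge1$ a solution with $S'>0$ and $wS'^2>V$. It has $S/r$ and $S'$ equal to $S'(0)+O(r^2)$ at the center, and $r^2(B\pi-S)\to b>0$ and $r^3S'\to2b$ at infinity. So it is regular. For $B=1$ its strict stability is the theorem of \cite{CDSS}. For general $B$ we use a convexity observed by Jeong \cite{Jeong}.

Take $\theta=F$ as the independent variable, and put $\ell=\log r$, $y=d\ell/d\theta$ and $s=\sin^2\theta$. The static energy is
\[
\frac12\int(wF'^2+V)\,dr=\int\Big[e^{\ell}\Big(\frac1{2y}+sy\Big)+e^{-\ell}\Big(\frac sy+\frac{s^2y}2\Big)\Big]d\theta .
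\]
The Hessians of the two terms in $(\ell,y)$ have determinants
\[
e^{2\ell}\big(\tfrac14y^{-4}+2sy^{-2}-s^2\big)\qquad\text{and}\qquad e^{-2\ell}s^2\big(y^{-4}+2sy^{-2}-\tfrac14s^2\big).
\]
The inequality $wS'^2>V$ implies $y^{-2}>s/2$, so the total Hessian is positive definite along $S$. Since $S$ is a critical point, $\cE$ is the integral of this Hessian form. Thus $\cE[\psi]\ge c_J\int_J\psi^2$ for all compactly supported $\psi$ and every compact interval $J\subset(0,\infty)$.

If $\eta$ had a first zero $r_0$, or were a zero mode, then cutoffs of $\eta$ on $(0,r_0)$, or on $(0,\infty)$, would have $\cE\to0$. This is a contradiction.
\end{proof}

In particular, a regular solution at which two branches merge must have a zero mode.

\section{Calculation of the critical quasinormal mode}

For $\psi=e^{-ikt}\phi(\rho)$, equation (\ref{puls}) reads
\begin{equation}\label{schr}
-\phi_{\rho\rho}+h_SU\phi=k^2\phi .
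\end{equation}
The outgoing solution is the one proportional to $e^{ik\rho}$ at infinity when $\operatorname{Im}k\ge0$. For other $k$ it is defined by analytic continuation. A number $k=\omega-i\gamma$ is a quasinormal frequency if the outgoing solution is regular at the center.

\begin{theorem}\label{th:qnm}
Let $S_n$ be strictly stable regular solutions whose parameters $(\alpha,S'(0),b,M_S)$ converge to those of a regular solution with a zero mode $\phi_*$. Normalize $r\phi_*\to1$ at infinity, and let $\|\phi_*\|^2=\int_0^\infty\phi_*^2\,d\rho$. There is $k_0>0$ such that, for large $n$, $S_n$ has exactly one quasinormal frequency in the sector
\[
\Sigma=\{0<|k|<k_0,\ |\arg k|<\pi/8\}.
\]
As $n\to\infty$ this frequency tends to zero, and
\begin{equation}\label{disp}
\gamma=\frac{1+o(1)}{2\|\phi_*\|^2}\,\omega^2 .
\end{equation}
\end{theorem}

\begin{proof}
For large $r$ the potential is analytic in $1/r$, and $\rho=r+2M_S\log r+\text{const}+O(1/r)$. So there is a large $\rho_1$, independent of $n$, such that
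\[
h_SU=\frac2{\rho^2}+\mathcal V(\rho),\qquad |\mathcal V|\lesssim|\rho|^{-5/2},
\]
with $\mathcal V$ analytic in the wedge $\rho=\rho_1+se^{i\theta}$, $s\ge0$, $0\le\theta\le\pi/4$.

The free outgoing solution is $j_k=(\rho^{-1}-ik)e^{ik\rho}$. Let $k\in\Sigma\cup\{0\}$ and work on the half-line $\theta=\pi/4$. There $|\rho^{-1}-ik|\asymp|\rho|^{-1}+|k|$ and $|e^{ik\rho}|\lesssim e^{-c|k|s}$. Hence $|j_k|\lesssim1/|\rho|$, and $|j_k(\sigma)/j_k(\sigma')|\lesssim1$ when $\sigma$ lies beyond $\sigma'$. We look for a solution $\phi_k^+=j_kg$ with
\[
g(\rho)=1+\int_\rho^\infty\Big(\int_\rho^\sigma\frac{j_k(\sigma)^2}{j_k(\sigma')^2}\,d\sigma'\Big)\mathcal V(\sigma)g(\sigma)\,d\sigma .
\]
The kernel is $O(|\sigma|^{-3/2})$, so iteration converges and $g=1+O(|\rho|^{-1/2})$. The solution is analytic in $k\in\Sigma$ and continuous in the parameters and in $k$, including $k=0$. For $\operatorname{Im}k\ge0$, Cauchy's theorem allows us to rotate the half-line to the real axis. So $\phi_k^+$ is the outgoing solution.

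Let $\phi_k^0$ be the regular solution, with $\phi_k^0/r^2\to1$ at the center. In the limit $n\to\infty$, $k\to0$, the solution $\phi_k^+$ tends to $\phi_*$ and $\phi_k^0$ tends to a multiple of it. So for small $k_0$ and large $n$ neither vanishes at $\rho_1$. The quasinormal frequencies in $\Sigma$ are then the zeros of
\[
\Delta(k)=\Big(\frac{\partial_\rho\phi_k^0}{\phi_k^0}-\frac{\partial_\rho\phi_k^+}{\phi_k^+}\Big)(\rho_1).
\]
Green's identity on the two sides of $\rho_1$ gives $\Delta(k)=\Delta(0)-k^2\Gamma(k)$, where
\[
\Gamma(k)=\frac{\int_0^{\rho_1}\phi_k^0\phi_0^0\,d\rho}{(\phi_k^0\phi_0^0)(\rho_1)}+\frac{\int_{\rho_1}^{\infty}\phi_k^+\phi_0^+\,d\rho}{(\phi_k^+\phi_0^+)(\rho_1)} .
\]
The second integral runs along the complex half-line, and its integrand is uniformly $O(|\rho|^{-2})$. By dominated convergence,
\[
\Gamma(k)\to\Gamma_*=\|\phi_*\|^2/\phi_*(\rho_1)^2\qquad\text{as } n\to\infty,\ k\to0 .
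\]
The Wronskian of $\eta\sim\rho^2$ and $\phi_0^+\sim\rho^{-1}$ equals $3$. Hence $\Delta(0)=3/(\eta\phi_0^+)(\rho_1)$ is positive, and it tends to zero with $n$.

Put $k_1=(\Delta(0)/\Gamma_*)^{1/2}$. Every zero in $\Sigma$ satisfies $k=k_1(\Gamma_*/\Gamma(k))^{1/2}$, so for small $k_0$ it lies in the disc $|k-k_1|<k_1/4$. By Rouch\'e's theorem this disc contains exactly one zero, and that zero is $k_1(1+o(1))$.

By Cauchy's estimate, $d\Delta/dk=-2k_1\Gamma_*(1+o(1))$ on the segment from $k=\omega-i\gamma$ to $\omega$. Therefore
\[
\Delta(\omega)=-2i\gamma\omega\Gamma_*(1+o(1)).
\]
On the other hand, for real frequency $\phi_\omega^0$ is real, and $\operatorname{Im}(\overline{\phi_\omega^+}\,\partial_\rho\phi_\omega^+)$ is constant and equal to $\omega^3$. Thus $\operatorname{Im}\Delta(\omega)=-\omega^3/|\phi_\omega^+(\rho_1)|^2$. Comparing the two expressions proves (\ref{disp}).
\end{proof}

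A mode with $\omega\to0^+$ and $\gamma\sim\omega^3$ would lie in $\Sigma$, so that law is excluded. The cubic power belongs instead to $-\operatorname{Im}k^2=2\omega\gamma$. This is Wigner's threshold law for $p$-waves \cite{Wigner}, and the proof shows that the long-range gravitational field does not change it.

\section{Nonlinear evolution and results}

We measure data by $|Y|_1=\sup\big(\jr^4|Y|+\jr^5|Y'|\big)$, where $Y\in C^1(0,\infty)$. The data below include $F(0,r)=S+f$ for every small $f$ that is smooth on $[0,\infty)$, smooth in $1/r$ at infinity, and zero at both ends.

\begin{theorem}\label{th:tail}
Let $S$ be a strictly stable regular solution with $\alpha\ge0$. There are $\varepsilon_0>0$ and $C$ with the following property. Suppose that $\varepsilon=|Y(0,\cdot)|_1\le\varepsilon_0$ and that $r^4Y(0,r)$ has a limit as $r\to\infty$. Then the ES equations have a unique solution for all $u\ge0$ with $|Y(u,\cdot)|_1$ locally bounded. It has no horizon, and
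\begin{equation}\label{decay}
|Y|+\jr|Y'|\le C\varepsilon\,(1+u+r)^{-4}.
\end{equation}
On each cone,
\begin{equation}\label{Fexp}
F=B\pi-\frac{\dot\mu(u)}r-\frac{\mu(u)}{r^2}-\frac{\kappa(u)}{r^3}+o(r^{-3}),\qquad \dot M=-\alpha\ddot\mu^2 ,
\end{equation}
with $\mu\to b$ and $M\to M_S$ as $u\to\infty$. The asymptotic formula (\ref{main}) holds uniformly in $r>0$, with
\begin{equation}\label{Lambda}
\Lambda=\frac83\Big(4M_Sb-2\kappa(0)-\int_0^\infty M\dot\mu\,du\Big).
\end{equation}
\end{theorem}

By (\ref{Sexp}), a field that is static outside a ball has $\kappa=2M\mu$. We call data \emph{localized} if
\[
\mu(0)=b,\qquad \kappa(0)=2M(0)b .
\]
This covers all data that agree outside a ball with a static field having the dipole moment of $S$.

\begin{corollary}\label{cor}
For localized data in Theorem~\ref{th:tail},
\begin{equation}\label{Lloc}
\Lambda=-\frac{8\alpha}3\int_0^\infty(3b+\mu)\,\ddot\mu^2\,du=-\frac{32}3\big(b+O(\varepsilon)\big)\big(M(0)-M_S\big).
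\end{equation}
If $\alpha>0$, $b>0$ and $\varepsilon_0$ is small enough, then
\[
-\Lambda\asymp\alpha b\int_0^\infty\big(\psi'^2+\psi^2/r^2\big)(0,r)\,dr .
\]
In particular, every such solution other than $S$ decays exactly as $t^{-4}$ at each fixed $r>0$.
\end{corollary}

We prove the linear decay estimate by compactness and a rigidity lemma, a scheme familiar from soliton stability theory. The same argument then identifies the tail.

\subsection{Linear estimates}

Let $\tau=1+u$, $v=u+2\rho$, and
\[
\Omega=(\tau+r)^{-4},\qquad W=\Omega\,(\tau^{-2}+\jr^{-2}).
\]
Note that $\tau^{-4}\jr^{-4}\le\tau^{-2}\jr^{-2}(\tau+r)^{-2}\le2W$. If $|Y|\le\Omega$, then (\ref{Ydef}) and (\ref{K}) give
\begin{equation}\label{psib}
\sum_{j\le2}|\Theta^j\psi|\lesssim\frac{r^2}{\tau^2(\tau+r)^2},\qquad \|\psi\|_X\lesssim\tau^{-2},\qquad |K\psi|+\jr|(K\psi)'|\lesssim W .
\end{equation}
Along an incoming ray whose speed lies between two positive constants, $\tau+r$ varies by a bounded factor. Hence
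\begin{equation}\label{rayint}
\int W\,du\lesssim\Omega,\qquad \int_{\{u\ge T,\ r\ge R\}}W\,du\lesssim\Big(\frac1T+\frac1R\Big)\Omega ,
\end{equation}
with $\Omega$ evaluated at the endpoint of the ray.

We consider the linear equation
\begin{equation}\label{lin}
2\dot Y-h_SY'-2h_S'Y=K\psi+G .
\end{equation}
Along the rays $v=\text{const}$ it reads
\begin{equation}\label{ray}
\frac{d}{du}(h_S^2Y)=\tfrac12h_S^2(K\psi+G).
\end{equation}
The function $Y_\eta=\eta''+2\eta'/r$ is a bounded static solution with $G=0$, and $Y_\eta\to6$ as $r\to\infty$.

\begin{lemma}\label{lem:rig}
Let $Y$ be bounded and continuous on $u\le0$, $r\ge0$. Suppose that for some constant $c$,
\begin{equation}\label{anc}
h_S^2Y(u,r)=c+\int_r^\infty(h_SK\psi)\big(u+2\rho(r)-2\rho(s),s\big)\,ds .
\end{equation}
Then $Y=\frac c6Y_\eta$.
\end{lemma}

\begin{proof}
The function $Y_\eta$ satisfies (\ref{anc}) with $c=6$, so we may assume $c=0$. After mollifying in $u$, we may also assume that all $u$-derivatives of $Y$ are bounded. They satisfy (\ref{anc}) too, and $\psi$ solves (\ref{puls}).

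If $|Y|\lesssim\jr^{-\sigma}$ with $0\le\sigma<2$, then $|K\psi|\lesssim\jr^{-2-\sigma}$, and (\ref{anc}) gives $|Y|\lesssim\jr^{-1-\sigma}$. Using this with $\sigma=0,1,\frac32$ we reach $|Y|\lesssim\jr^{-5/2}$. So $\psi'=O(r^{-3/2})$ and $\psi\to\psi_0(u)$ as $r\to\infty$, uniformly in $u$. The same holds for $u$-derivatives. The energy is thus bounded, and by (\ref{puls}),
\[
\frac{d\cE}{du}=-4\int_0^\infty\dot\psi\dot\psi'\,dr=-2\dot\psi_0^2 .
\]

Let $\cE_-$ be the limit of $\cE$ as $u\to-\infty$. A sequence of translates of $\psi$ converges to a solution $\tilde\psi$ defined for all real $u$ and obeying the same bounds. By dominated convergence its energy is identically $\cE_-$, so $\tilde\psi_0$ is constant.

Let $\chi$ be a Schwartz function with $\hat\chi\in C_c^\infty(\mathbb R\setminus\{0\})$, and let $\varphi=\chi*\tilde\psi$, the convolution being in $u$. Then $\varphi=\chi_1*\dot\varphi$ for another Schwartz function $\chi_1$. So $\sup_u|\varphi|\lesssim\sup_u|\dot\varphi|$ at each $r$. The functions $f_+=h_S\varphi'$ and $f_-=2\dot\varphi-f_+$ tend to zero as $r\to\infty$, uniformly in $u$, and they satisfy
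\[
f_-'=-U\varphi,\qquad (2\partial_u-h_S\partial_r)f_+=-h_SU\varphi .
\]
Integrating both from infinity, we see that $n(r)=\sup_u(|f_+|+|f_-|)$ obeys $n(r)\lesssim\int_r^\infty|U|\,n\,ds$. As $U$ is integrable at infinity, Gronwall's inequality gives $n=0$. Hence $\varphi=0$.

The Fourier transform of the bounded function $\tilde\psi(\cdot,r)$ is therefore supported at the origin, so $\tilde\psi$ is static. It is then a bounded multiple of $\eta$, which means that it is zero. Thus $\cE_-=0$. Since $\cE$ is nonincreasing, (\ref{energy}) gives $\psi=0$.
\end{proof}

\begin{lemma}\label{lem:lim}
Let $Y_n$ solve (\ref{lin}) with source $G_n$ for $0\le u\le u_n$, where $u_n\to\infty$. Assume that $|Y_n|\lesssim\Omega$ and $|G_n|\lesssim W$ uniformly in $n$, and that

(a) $u_n^4G_n(u_n+u,r)\to0$ uniformly on bounded subsets of $\{u\le0,\ r>0\}$;

(b) for each fixed $T$, $(2r)^4Y_n(T,r)\to c_T$ as $n,r\to\infty$, and $c_T\to c$ as $T\to\infty$.

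\noindent Then $v^4Y_n(u_n,r)-\frac c6Y_\eta(r)\to0$ uniformly in $r$.
\end{lemma}

\begin{proof}
Integrate (\ref{ray}) from time $T$ to a point $(u_n+u,r)$, with $u\le0$ bounded. By (b), (\ref{psib}) and (\ref{rayint}), for fixed $T$ and $R$ and uniformly in $r$,
\begin{equation}\label{split}
v^4h_S^2Y_n=c_T+v^4\int_{\min(r,R)}^Rh_S(K\psi_n+G_n)\,ds+O\Big(\frac1T+\frac1R\Big)+o(1).
\end{equation}
The integral is taken along the ray. For $r\ge R$ it is absent. Since $Y_\eta\to6$ and $h_S\to1$ at infinity, it remains only to prove convergence for bounded $r$.

The functions $\hat Y_n(u,r)=u_n^4Y_n(u_n+u,r)$ are bounded for $-u_n/2\le u\le0$. The integrated form of (\ref{lin}) is
\[
2\dot\psi'=(h_S\psi')'-U\psi+r^{-2}\int_0^rs^2G\,ds .
\]
Together with (\ref{Ydef}), it shows that $\hat\psi_n$ and $\hat\psi_n'$ are locally equi-Lipschitz. Along a subsequence they converge locally uniformly, and so does $K\hat\psi_n$.

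In (\ref{split}) use (a), let $n\to\infty$, and then let $T,R\to\infty$. We find that $\hat Y_n$ converges locally uniformly to a bounded solution of (\ref{anc}). By Lemma~\ref{lem:rig} the limit is $\frac c6Y_\eta$, whichever subsequence was chosen.
\end{proof}

\begin{lemma}\label{lem:lin}
If $Y$ solves (\ref{lin}) for $0\le u\le T$ and $Y/\Omega$ is bounded, then
\[
\sup\frac{|Y|}\Omega\le C\Big(\sup\jr^4|Y(0,r)|+\sup\frac{|G|}W\Big),
\]
with $C$ independent of $T$.
\end{lemma}

\begin{proof}
Otherwise there are solutions with $\sup|Y_n|/\Omega=1$ for which the bracket tends to zero. Choose points $(u_n,r_n)$ at which $|Y_n|\ge\Omega/2$.

The map $Y\mapsto K\psi$ is bounded in the norm $\sup\jr^4|\cdot|$. So (\ref{ray}) and Gronwall's inequality show that $Y_n\to0$ in this norm on bounded time intervals. Hence $u_n\to\infty$, and Lemma~\ref{lem:lim} applies with $c_T=0$. Its conclusion contradicts the choice of $(u_n,r_n)$.
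\end{proof}

\subsection{Proof of Theorem \ref{th:tail}}

\emph{Local existence.} Differentiating (\ref{Yeq}) gives
\begin{equation}\label{Yr}
(2\partial_u-h\partial_r-3h')Y'=2h''Y+Q' .
\end{equation}
Solve (\ref{Yeq}) iteratively along rays, computing $h$ and $Q$ from the preceding iterate. We have $\|\psi\|_X\lesssim\sup\jr^4|Y|$. By Lemma~\ref{lem:str} and (\ref{Yr}), for small data the iterates stay bounded in $|\cdot|_1$ on a time interval of fixed length.

The difference of two iterates solves a transport equation with source $\delta h\,Y'+2\,\delta h'\,Y+\delta Q$. So the iteration contracts in $\sup\jr^4|\cdot|$ if the interval is short. The limit solves a linear transport equation whose coefficients are $C^1$ in $r$, and hence is $C^1$ for $r>0$. The difference estimate also gives uniqueness.

\emph{Global existence and decay.} For a solution on $[0,T]$ let
\[
\mathfrak a=\sup\frac{|Y|+\jr|Y'|}{\Omega},\qquad \mathfrak b=\sup\frac{|Y|}\Omega ,
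\]
and suppose that $\mathfrak a$ is small. The solution satisfies (\ref{lin}) with
\begin{equation}\label{G}
G=(h-h_S)Y'+2(h-h_S)'Y+(Q-K\psi).
\end{equation}
By (\ref{psib}), $\|\psi\|_X\lesssim\mathfrak b\tau^{-2}$. Lemma~\ref{lem:str} and Taylor's formula then give
\[
|h-h_S|+\jr|(h-h_S)'|\lesssim\frac{\mathfrak b}{\tau^2\jr},\qquad
|Q-K\psi|+\jr|(Q-K\psi)'|\lesssim\frac{\mathfrak b^2}{\tau^4\jr^4}.
\]
Thus $|G|\lesssim\mathfrak a^2W$, and Lemma~\ref{lem:lin} yields $\mathfrak b\lesssim\varepsilon+\mathfrak a^2$.

The right side of (\ref{Yr}) is $O(\mathfrak bW/\jr)$. Along the rays of $h$, the coefficient $h'$ is integrable and $r$ increases toward the past. So (\ref{rayint}) gives $\jr|Y'|\lesssim(\varepsilon+\mathfrak b)\Omega$. Altogether,
\[
\mathfrak a\lesssim\varepsilon+\mathfrak a^2 .
\]
By (\ref{Yeq}) and (\ref{Yr}), the ratio defining $\mathfrak a$ is uniformly Lipschitz along rays on bounded time intervals. So $\mathfrak a$ is continuous in $T$. For small $\varepsilon$ we conclude that $\mathfrak a\lesssim\varepsilon$ and that the solution is global. This proves (\ref{decay}). It also shows that $N$ stays close to $N_S$ and that $M\to M_S$.

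\emph{Null infinity.} By (\ref{Ydef}) and (\ref{decay}), $\psi=\psi_0+\psi_1/r+O(r^{-2})$ and $r^2\psi'\to-\psi_1$, where
\[
\psi_0=\int_0^\infty sY\,ds=O(\varepsilon\tau^{-2}),\qquad \psi_1=-\int_0^\infty s^2Y\,ds=O(\varepsilon\tau^{-1}).
\]
Multiplying (\ref{psieq}) by $r^2$, integrating in $u$ and letting $r\to\infty$, we get $\dot\psi_1=\psi_0$.

The first two terms of (\ref{G}) are $O(r^{-6})$. So Lemma~\ref{lem:str} gives $r^4(K\psi+G)\to2M\psi_0$, boundedly on bounded time intervals. By (\ref{ray}), the limit $I(u)=\lim_{r\to\infty}r^4Y$ exists for every $u$, and
\begin{equation}\label{NP}
I(u)=I(0)+\int_0^uM\psi_0\,du .
\end{equation}
This is the balance law for the Newman-Penrose charge \cite{NP} of the dipole field. The integral converges as $u\to\infty$.

We now have $\psi=\psi_0+\psi_1/r+I/(2r^2)+o(r^{-2})$ and $F-S=r^{-1}\psi\,(1+O(r^{-4}))$. With (\ref{Sexp}) this proves the expansion in (\ref{Fexp}), where
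\[
\mu=b-\psi_1,\qquad \kappa=2M_Sb-I/2 .
\]
Integrating (\ref{psieq}) in $r$ shows that $\dot\psi\to\dot\psi_0=-\ddot\mu$ locally uniformly in $u$. So (\ref{flux}) gives $\dot M=-\alpha\ddot\mu^2$. By (\ref{NP}), the number in (\ref{Lambda}) equals $\frac83I(\infty)$.

\emph{The tail.} We apply Lemma~\ref{lem:lim} with $Y_n=Y$ and any sequence $u_n\to\infty$. Condition (b) holds with $c_T=16I(T)$, so $c/6=\Lambda$.

For (a), fix $R$. The first two terms of (\ref{G}) are $O(\tau^{-6})$ on $r\le R$. For the third, let $\chi$ be a compactly supported cutoff equal to $1$ on $[0,R]$. On that interval $m$ and $\beta-\beta(u,0)$ depend only on the restriction of $\psi$ to it. Hence on $[0,R]$,
\[
Q[\psi]=e^{\beta[\psi](0)-\beta[\chi\psi](0)}\,Q[\chi\psi].
\]
The prefactor is $1+O(\tau^{-2})$, and $\|\chi\psi\|_X\lesssim_R\tau^{-4}$ by (\ref{psib}). So $Q-K\psi=O(\tau^{-6})$ on $[0,R]$, and (a) holds.

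Since $v/(u+2r)\to1$ uniformly as $u\to\infty$, the lemma gives
\[
(u+2r)^4\,Y(u,r)=\Lambda Y_\eta(r)+o(1)\qquad\text{uniformly in } r .
\]
By (\ref{Ydef}), the quantity $r^{-2}u^2(u+2r)^2\psi$ is the average of $\frac16(u+2s)^4Y(u,s)$ with respect to the probability measure
\[
\frac{6u^2(u+2r)^2}{r^3}\,\frac{(r-s)s}{(u+2s)^4}\,ds\qquad\text{on }[0,r].
\]
If $r$ stays bounded as $u\to\infty$, this measure is $(1+o(1))\,6r^{-3}(r-s)s\,ds$, and the average is $\Lambda\eta/r^2+o(1)$. If $r\to\infty$ too, the mass of every fixed interval tends to zero. The average then tends to $\Lambda$, which is also the limit of $\Lambda\eta/r^2$.

Finally, $\eta\asymp r^2$ and $F-S=w_S^{-1/2}\psi\,(1+O(\tau^{-2}))$ uniformly in $r$. This proves (\ref{main}). \qed

\subsection{The amplitude}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose first only that $\kappa(0)=2M(0)\mu(0)$. Integrating by parts in (\ref{Lambda}) gives
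\begin{equation}\label{Lstat}
\Lambda=8\big(M_Sb-M(0)\mu(0)\big)-\frac{8\alpha}3\int_0^\infty\mu\,\ddot\mu^2\,du .
\end{equation}
Formula (\ref{Lloc}) follows from $\mu(0)=b$, $M(0)-M_S=\alpha\int\ddot\mu^2du$ and $\mu=b+O(\varepsilon)$.

It remains to show that $M(0)-M_S\asymp\alpha\mathfrak n^2$, where $\mathfrak n$ is the $L^2$ norm of $|\psi'|+|\psi|/r$ at $u=0$. By (\ref{var}),
\[
\delta M=\alpha\int_0^\infty\big(h\psi'\delta\psi'+e^\beta H\,\delta\psi\big)dr .
\]
So the function $s\mapsto M[s\psi]$ has first derivative $0$ and second derivative $\alpha\cE[\psi]$ at $s=0$.

To bound the third derivative, put $z=r/\jr^2$ and $\nu=(|\psi'|+|\psi|/r)/z$. Then $|\zeta|\le\nu\lesssim\varepsilon$ and $\int\nu^2z^2dr=\mathfrak n^2$. The types of $V$ and $A_1$ give
\[
|\partial_s^jV|+|\partial_s^jZ^2|\lesssim\nu^jz^2\qquad(0\le j\le3).
\]
By (\ref{metric}) it follows that
\[
|\partial_s\beta|\lesssim\min(\varepsilon,\mathfrak n/r),\qquad|\partial_s^2\beta|\lesssim\mathfrak n^2/r,\qquad|\partial_s^3\beta|\lesssim\varepsilon\mathfrak n^2/r .
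\]
Now differentiate $M=\frac\alpha2\int e^\beta(V+Z^2)dr$ three times in $s$. Since $z^2(1+r^{-2})$ is integrable, every term is $O(\alpha\varepsilon\mathfrak n^2)$. Thus
\[
M(0)-M_S=\tfrac\alpha2\,\cE[\psi]+O(\alpha\varepsilon\mathfrak n^2),
\]
and (\ref{energy}) completes the proof.
\end{proof}

Localized data are plentiful. Take a small smooth $\psi_c$ with compact support in $(0,\infty)$, and a cutoff $\chi$ that vanishes near the center and equals $1$ near infinity. The datum $\psi=\psi_c+\lambda\chi/r^2$ is localized exactly when $\lambda=-2b(M[\psi]-M_S)$. Since $M$ is stationary at $\psi=0$, this equation has a unique small solution $\lambda$, and it is quadratic in $\psi_c$.

Formula (\ref{Lstat}) separates three sources of the $t^{-4}$ decay.

\begin{itemize}
\item If the initial dipole moment differs from $b$, then $\Lambda=8M_S(b-\mu(0))+O(\varepsilon^2)$. This tail is linear. It is the decay found by Price \cite{Price} for an initially static multipole, so the exponent $4$ alone does not show that a tail is nonlinear.
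\item If the dipole moments agree, the linear term is absent. The tail is then the quadratic effect (\ref{Lloc}), caused by the loss of mass in the dipole field of the Skyrmion.
\item The vacuum $S=0$ is strictly stable, with $b=0$ and $\eta=r^2$. There only the cubic term $-\frac{8\alpha}3\int\mu\ddot\mu^2du$ survives. Replacing $-\mu$ by the generating function of the free wave reproduces the third-order formula of \cite{BChRZ,Z2}, including its coefficient. Theorem~\ref{th:tail} proves the exact version of that formula.
\end{itemize}

For $\alpha=0$ the right side of (\ref{Lstat}) vanishes, in agreement with the faster decay found in flat space \cite{BChR}.

\end{document}
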